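# Uniqueness for superprocesses with interactive branching rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for superprocesses whose branching rate $\gamma(\mu,x)$ depends on both the location $x$ and the whole population $\mu$. The spatial motion is an arbitrary conservative Feller process, for instance Brownian motion in any dimension. The rate is assumed nondegenerate, weakly continuous in $\mu$, and of class $C^{1+\beta}$ in $\mu$ with respect to total variation, for some $\beta>0$. No smallness and no regularity in $x$ are needed. A counterexample shows that $C^{1+\beta}$ cannot be replaced by Lipschitz.

## 1. The problem and the results

Let $E$ be a locally compact separable metric space. Let $(S_t)$ be a conservative Feller semigroup on $C_0(E)$ with generator $A$, and put $A1=0$. Let $\mathcal M$ be the space of finite measures on $E$ with the weak topology, and write $|\mu|=\mu(E)$.

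A continuous adapted $\mathcal M$-valued process $X$ solves $\mathrm{MP}(A,\gamma,b)$ if, for each $\phi\in D(A)+\mathbb R1$,
$$M_t(\phi)=X_t(\phi)-X_0(\phi)-\int_0^tX_s\big(A\phi+b(X_s,\cdot)\phi\big)\,ds$$
is a continuous local martingale with
$$\langle M(\phi)\rangle_t=\int_0^tX_s\big(\gamma(X_s,\cdot)\phi^2\big)\,ds .$$

Existence for bounded continuous coefficients is classical [MR]. When $\gamma$ depends on $\mu$, the branching property and the log-Laplace equation are lost. Perkins [P2, §V.5] records uniqueness in law with such rates as an open problem.

### Previous results

- An interactive growth rate $b$ is handled by Dawson's Girsanov theorem [D].
- Interactive motion was treated by Perkins [P1] and by Donnelly and Kurtz [DK]. A rate $\gamma(\mu)$ that does not depend on location can be transferred to the motion by a time change.
- For rates $\gamma(\mu,x)$, uniqueness is known for finite $E$ [ABBP, BP1]. It is also known for a class of Markov chains on countable $E$ with Hölder coefficients [BP2].
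- For the Fleming–Viot analogue, Dawson and March [DM] treated perturbations of a constant rate that are small in a strong norm.
- For Brownian motion on $\mathbb R$, Ji, Xiong and Yang [JXY] treated certain rates that are piecewise constant in space. Li, Xiong and Yang [LXY] recently treated local rates $G(x,u_t(x))$, where $u_t$ is the density of $X_t$. Both use the one-dimensional density.

To my knowledge, uniqueness was open even for Brownian motion on $\mathbb R^d$ with $\gamma(\mu,x)=g(\rho*\mu(x))$, for general smooth $\rho$ and smooth positive $g$. Rates of this form arise in spatial ecology, where the lack of a general uniqueness theorem is noted in [EKLRT].

### New results

Write $\Delta_\nu f(\mu)=f(\mu+\nu)-f(\mu)$. Differences of $\gamma$ act on its first argument.

**Theorem 1.** *Let $\gamma,b:\mathcal M\times E\to\mathbb R$ be Borel, with $\gamma(\cdot,x)$ continuous for each $x$, and let $\beta\in(0,1]$. Suppose that for every $R$ there is $K$ such that, whenever $\mu,\nu,\nu'\in\mathcal M$, $|\mu+\nu+\nu'|\le R$ and $x\in E$, we have $|b(\mu,x)|\le K$ and*
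$$K^{-1}\le\gamma(\mu,x)\le K,\qquad|\Delta_\nu\gamma(\mu,x)|\le K|\nu|,\qquad|\Delta_\nu\Delta_{\nu'}\gamma(\mu,x)|\le K|\nu||\nu'|^\beta.\tag{1}$$
*Then any two solutions of $\mathrm{MP}(A,\gamma,b)$ with the same initial law have the same law.*

For example, the theorem applies to $\gamma(\mu,x)=g\big(\int\rho(x,y)\mu(dy)\big)$ for every bounded continuous $\rho:E^2\to\mathbb R^k$ and every positive $g\in C^{1,\beta}_{\rm loc}(\mathbb R^k)$.

**Theorem 2.** *Theorem 1 fails for $\beta=0$. There are a Feller motion and a jointly continuous $\gamma$, bounded between positive constants and uniformly Lipschitz in $\mu$ for total variation, such that $\mathrm{MP}(A,\gamma,0)$ has two solutions with the same deterministic initial state and different laws.*

Theorem 1 does not treat interactive motion or immigration. It also does not cover the rougher rates that [BP2] and [LXY] allow in their special settings.

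### The method

We prove a $C^{2+\alpha}$ bound for the approximating particle systems that is uniform in the number of particles (Theorem 3). The obstacle is that an added mass $\ell$ lives for a time of order $\ell$ and changes everyone else's branching rate by order $\ell$. A direct estimate of this effect is scale invariant and has no small constant.

The missing small factor comes from a genealogical estimate, which has a parallel in the calculus of Depperschmidt and Greven [DG]. They decompose a Feller population into single-ancestor families of depth $h$, and compute moments by tracing sampled lineages back until they coalesce. Their theorems do not apply to our rates, but like them we work with single-ancestor families. Tracing pairs back to their common ancestor lets us control the *diagonal* second derivative, which appears in the generator, by the *off-diagonal* one. The latter is controlled by an energy estimate along a size-biased, or immortal, line as in [Ev, DG].

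Other borrowed ideas are Poissonization (see [KR]), the Bernstein–Oleinik method of differentiating a degenerate equation, and Marchaud's inequality. Proving uniqueness through uniform bounds on approximating backward equations is a classical strategy, also used in [LXY].

## 2. Particle systems

In Sections 2–5 we assume that (1) holds for all $\mu,\nu,\nu'$ with a single $K\geq 1$. We also assume that, for some $R\ge1$,
$$\gamma(\mu,\cdot)=1\quad\text{when }|\mu|\ge R .\tag{2}$$
For $0\le p\le\beta$ it follows that $|\Delta_\nu\gamma|\le K|\nu|^p$ and $|\Delta_\nu\Delta_{\nu'}\gamma|\le2K|\nu||\nu'|^p$.

Fix $0<\alpha<\min(\beta,1/4)$. Constants $C$ depend only on $K,R,\alpha,\beta$.

Fix $N\ge1$ and put $\varepsilon_x=\delta_x/N$. Let $\mathcal M_N$ be the set of finite sums of such particles. For $f$ on $\mathcal M_N$, define
$$D_xf=N\Delta_{\varepsilon_x}f,\qquad Hf(\mu,x)=D_xD_xf(\mu-\varepsilon_x)\quad(x\text{ a particle of }\mu),$$
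$$T_gf(\mu)=\tfrac12\int g(x)Hf(\mu,x)\,\mu(dx),\qquad Bf(\mu)=T_{\gamma(\mu,\cdot)}f(\mu).$$

A *system* consists of finitely many particles moving independently according to $(S_t)$. A particle *with rate $g$* splits in two at rate $Ng/2$ and dies at rate $Ng/2$. Here $g\in[1/K,K]$ may depend measurably on time, the particle and the configuration. Particles may carry inherited colours, and a *subpopulation* consists of all particles of given colours. The particle number is dominated by a Yule process, so all its moments are finite.

Let $Z$ be the system in which a particle at $x$ has rate $\gamma(Z_s,x)$, and let $P_t$ be its semigroup. We also write $S_t$ for the semigroup of independent motions on $\mathcal M_N$. For bounded Borel $F$, the function $u_s=P_{t-s}F$ satisfies the backward equation
$$u_s=S_{t-s}F+\int_s^tS_{r-s}Bu_r\,dr.\tag{3}$$

A process has *drift* $d_s$ if subtracting $\int d_s\,ds$ leaves a martingale. It has *drift at least* $d_s$ if this leaves a submartingale. The drift of a function of time and configuration is its drift under motion alone, plus the usual jump terms. To see this, construct the system by thinning Poisson clocks independent of the motion, and argue between consecutive rings. In particular, no function below needs to lie in the domain of $A$.

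By (3), $u_s$ has drift $-Bu_s$ under motion alone. Hence, for a subpopulation $Y$ of any system,
$$u_s(Y_s)\quad\text{has drift}\quad\tfrac12\int\big(g-\gamma(Y_s,x)\big)Hu_s(Y_s,x)\,Y_s(dx).\tag{4}$$
The integral is a sum over particles, and $g$ is the actual rate of the particle.

Let $\|f\|$ be the least constant $c$ such that, for all $x,y\in E$ and $\nu\in\mathcal M_N$,
$$|f|\le c,\qquad|D_xf|\le c,\qquad|D_xD_yf|\le c,\qquad|\Delta_\nu D_xD_yf|\le c|\nu|^\alpha .$$

**Theorem 3.** *For all $N$, all $t\ge0$ and all bounded Borel $F$, we have $\|P_tF\|\le Ce^{Ct}\|F\|$.*

## 3. Three preliminary lemmas

**Lemma 4 (family sizes).** *Let $m_1,m_2$ be the masses of two disjoint subpopulations of a system with deterministic initial state.*

*(a) The processes $m_1$ and $m_1m_2$ are martingales. The drifts of $m_1^2$, $m_1^3$ and $m_1m_2^2$ are at most $Km_1$, $3Km_1^2$ and $Km_1m_2$, respectively.*

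*(b) For $0<p\le1$,*
$$\mathbb E[m_1(s)m_2(s)^p]\le Cm_1(0)m_2(0)s^{p-1}.$$
*This also holds with the factor $m_1$ omitted on both sides.*

*Proof.* Part (a) follows from the jump rates.

For (b), put $y_r=(1+N(s-r)/(2K))^{-1}$, so that $\dot y=Ny^2/(2K)$ and $y_s=1$. Put $n=Nm_2$. The time derivative of $1-(1-y_r)^n$ is $n(1-y_r)^{n-1}\dot y_r$, and its jump drift is at most the negative of this. Thus $m_1(1-(1-y_r)^n)$ is a supermartingale, and
$$\mathbb E[m_1(s)\mathbf 1_{m_2(s)>0}]\le 2Km_1(0)m_2(0)/s .$$
Interpolate with $\mathbb E[m_1(s)m_2(s)]=m_1(0)m_2(0)$ by Hölder's inequality. The proof without $m_1$ is the same. ∎

Define the seminorm
$$[f]=\sup\frac{|\Delta_{\nu_1}\Delta_{\nu_2}\Delta_{\nu_3}f(\mu)|}{(\max_i|\nu_i|)^{2+\alpha}},$$
where $\mu\in\mathcal M_N$ and the $\nu_i\in\mathcal M_N$ are nonzero.

**Lemma 5 (interpolation).** *For every $\rho>0$,*
$$|\Delta_{\nu_1}\Delta_{\nu_2}f|\le\|f\||\nu_1||\nu_2|,\qquad|\Delta_{\nu_1}\Delta_{\nu_2}\Delta_{\nu_3}f|\le\|f\||\nu_1||\nu_2||\nu_3|^\alpha,\tag{5}$$
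$$|D_xD_yf|\le C\big(\rho^{-2}\|f\|_\infty+\rho^\alpha[f]\big).\tag{6}$$
*Moreover $[f]\le\|f\|\le C_*(\|f\|_\infty+[f])$, where $C_*\ge1$ depends only on $\alpha$.*

*Proof.* Adding the particles of $\nu_1$ and $\nu_2$ one at a time gives (5), and hence $[f]\le\|f\|$.

For $r=2^j/N$ with $j\ge0$, put $f_r=r^{-2}\Delta_{r\delta_x}\Delta_{r\delta_y}f$. The identity $\Delta_{2\nu}=2\Delta_\nu+\Delta_\nu^2$ gives $|f_{2r}-f_r|\le2[f]r^\alpha$. Summing over scales,
$$|D_xD_yf-f_r|\le C[f]r^\alpha .$$
For $\rho\ge1/N$, taking $r\in[\rho,2\rho)$ proves (6). For $\rho<1/N$, use $|D_xD_yf|\le4N^2\|f\|_\infty$.

Taking $r\in[|\nu|,2|\nu|)$ gives $|\Delta_\nu D_xD_yf|\le C[f]|\nu|^\alpha$. Finally, $|D_xf-\Delta_{\delta_x}f|\le\|D_xD_xf\|_\infty$. Together with (6) for $\rho=1$, these bounds prove the last assertion. ∎

**Lemma 6 (concentration).** *Start $Z$ from $\mu\in\mathcal M_N$, and let $s\le1$. Then*
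$$\operatorname{Var}\gamma(Z_s,x)\le C(s^\beta+1/N).$$
*If $|\mu|>2R$, then also $\mathbb P(|Z_s|<R)\le Cs$.*

*Proof.* Lemma 4(a) gives $\operatorname{Var}|Z_s|\le Ks|\mu|$. For $|\mu|>2R$, both claims follow from Chebyshev's inequality and (2).

Suppose $|\mu|\le2R$. Let $Q$ be the semigroup of the system with constant rate $1$, in which different families are independent. Put
$$c=Q_s[\gamma(\cdot,x)](\mu),\qquad f=(\gamma(\cdot,x)-c)^2 .$$
Deleting a family changes $\gamma$ by at most $K$ times its mass. The Efron–Stein inequality therefore gives
$$Q_sf(\mu)\le K^2N|\mu|(N^{-2}+s/N).$$

By the product rule, $|\Delta_\nu\Delta_{\nu'}f|\le C|\nu||\nu'|^\beta$. Apply this with $\nu,\nu'$ the families at time $r$ of two added particles. Lemma 4(b) gives $|D_yD_zQ_rf|\le Cr^{\beta-1}$. Formula (4), for $Q$ in place of $P$, now yields
$$\operatorname{Var}\gamma(Z_s,x)\le\mathbb Ef(Z_s)\le Q_sf(\mu)+Cs^\beta.\qquad∎$$

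## 4. The genealogical estimate

The next proposition says that a solution of the backward equation with small amplitude has a small diagonal second derivative, on average over the population.

**Proposition 7.** *Let $h>0$ and $w_s=P_{3h-s}f$ for $0\le s\le3h$. Suppose that $|f|\le a$ and $\sup_s\|w_s\|\le\lambda$. If $Z$ starts from $\mu$, then*
$$\frac1h\int_0^h\mathbb E\int|Hw_s(Z_s,x)|^2Z_s(dx)\,ds\le C(1+|\mu|)\big(a\lambda h^{-3/2}+\lambda^2h^{2\alpha}\big).$$

*Proof.* By homogeneity we may take $\lambda=1$. The left side is then at most $|\mu|$, so we may assume $ah^{-3/2}\le1$. Write $Z_s=\sum_i\varepsilon_{x_i}$ and set
$$V_s=\frac1N\sum_i|D_{x_i}w_s(Z_s-\varepsilon_{x_i})|^2,\qquad W_s=\frac1{N^2}\sum_{i\ne j}|D_{x_i}D_{x_j}w_s(Z_s-\varepsilon_{x_i}-\varepsilon_{x_j})|^2 .$$

**Step 1: one sampled individual.** The martingale $w_s(Z_s)$ is bounded by $a$. Deaths contribute at least $V_s/(2K)$ to the rate of its predictable quadratic variation. Hence
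$$\int_0^{3h}\mathbb EV_s\,ds\le2Ka^2.\tag{7}$$

**Step 2: two sampled individuals.** Fix a particle at $x$. Put $\eta=Z_s-\varepsilon_x$, $g=\gamma(Z_s,\cdot)$ and $v=D_xw_s$. Under motion alone, $v(\eta)$ has drift
$$-D_xBw_s(\eta)=-\big[T_gv+\tfrac12g(x)D_xv+T_{D_x\gamma(\eta,\cdot)}w_s\big](\eta).$$
Its square has drift at least $2v(\eta)$ times this expression.

Branching of the other particles adds $T_g(v^2)(\eta)$ to the drift of the term $v(\eta)^2$. A split of the chosen particle replaces this term by $2v(\eta+\varepsilon_x)^2$, and its death replaces the term by $0$. These two events add $g(x)D_x(v^2)(\eta)$. We have $D_x(v^2)\ge2vD_xv$ and
$$T_g(v^2)(\eta)\ge2vT_gv(\eta)+\tfrac12\int g(y)|D_yv(\eta-\varepsilon_y)|^2\eta(dy).$$

The terms containing $T_gv$ cancel. By (1) and (2), $|D_xv|+|T_{D_x\gamma(\eta,\cdot)}w_s(\eta)|\le C$. Summing over particles shows that $V_s$ has drift at least
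$$W_s/(2K)-C(|Z_s|V_s)^{1/2}.$$
By (7), there is $r\in[2h,3h]$ with $\mathbb EV_r\le2Ka^2/h$. Integrate the drift up to time $r$, and use Cauchy–Schwarz and (7). This gives
$$\int_0^{2h}\mathbb EW_s\,ds\le C\big(a^2/h+a\sqrt{h|\mu|}\big).\tag{8}$$

**Step 3: the two families created by a split.** Let $r\le s\le 2h$. Suppose that at time $r$ a particle at $x$ in a configuration $\zeta$ splits. Let $Y^1,Y^2$ be the families of its two children, with masses $m_1,m_2$, and let $Y^0$ be the rest of the population. Write $\mathbb E_*$ for expectation for the system started in this way.

The process $\Xi_q=\Delta_{Y^1_q}\Delta_{Y^2_q}w_q(Y^0_q)$, $q\in[r,s]$, starts at $\Xi_r=N^{-2}Hw_r(\zeta,x)$.

Let $\gamma_0,\gamma_1,\gamma_2,\gamma_{12}$ denote $\gamma$ evaluated at $Y^0$, $Y^0+Y^1$, $Y^0+Y^2$ and $Y^0+Y^1+Y^2$. Define $U_0,U_1,U_2$ in the same way from $Hw_q$. Every particle has rate $\gamma_{12}$. By (4), the drift of $\Xi$ is $-\frac12$ times
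$$\int\Big[\sum_{i=1}^2(\gamma_{12}-\gamma_i)(U_i-U_0)+(\gamma_{12}-\gamma_1-\gamma_2+\gamma_0)U_0\Big]dY^0+\sum_{i=1}^2\int(\gamma_{12}-\gamma_i)U_i\,dY^i .$$
Here $|U_i|\le1$ and $|U_i-U_0|\le m_i^\alpha$, and the first integral vanishes if $|Y^0|\ge R$. So the drift is bounded in absolute value by $C(m_1m_2^\alpha+m_2m_1^\alpha)$. Lemma 4(b) gives
$$|N^2\mathbb E_*\Xi_s-Hw_r(\zeta,x)|\le C\int_r^s(q-r)^{\alpha-1}dq\le Ch^\alpha.\tag{9}$$

Put $k(y,z)=D_yD_zw_s(Z_s-\varepsilon_y-\varepsilon_z)$. Adding the particles of $Y^1_s$ and $Y^2_s$ one at a time shows that
$$\Big|\Xi_s-\iint k\,dY^1_s\,dY^2_s\Big|\le m_1m_2(m_1+m_2-2/N)_+^\alpha .$$
By Lemma 4(a), the weight $N^2m_1(s)m_2(s)$ has mean one, and under this weight $m_1+m_2-2/N$ has mean at most $2K(s-r)$. By Jensen's inequality, the last error has expectation at most $CN^{-2}h^\alpha$. Combining this with (9) and Cauchy–Schwarz,
$$|Hw_r(\zeta,x)|^2\le2N^2\,\mathbb E_*\iint k^2\,dY^1_s\,dY^2_s+Ch^{2\alpha}.\tag{10}$$

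**Step 4: summing over common ancestors.** Let $s\in[h,2h]$. In $W_s$, keep only the pairs whose lineages separated during $[0,h]$, and group them by the split that separated them. Splits occur with intensity $\frac12N^2\gamma(Z_r,x)Z_r(dx)\,dr$, and each pair occurs in two orders. The Markov property at the splits gives
$$\mathbb EW_s\ge\int_0^h\mathbb E\int\gamma(Z_r,x)\,N^2\,\mathbb E_*\Big[\iint k^2\,dY^1_s\,dY^2_s\Big]Z_r(dx)\,dr,$$
where $\mathbb E_*$ refers to a split at $(r,x)$ in $\zeta=Z_r$. By (10),
$$\int_0^h\mathbb E\int|Hw_r(Z_r,x)|^2Z_r(dx)\,dr\le2K\,\mathbb EW_s+C|\mu|h^{1+2\alpha}.$$
Average over $s\in[h,2h]$, apply (8), and divide by $h$. The resulting bound is
$$C\big(a^2h^{-3}+ah^{-3/2}\sqrt{|\mu|}+|\mu|h^{2\alpha}\big).$$
Since $ah^{-3/2}\le1$, this proves the proposition. ∎

## 5. Proof of Theorem 3

Let $\Gamma(t)=\sup\{\|P_sF\|:s\le t,\ \|F\|\le1\}$. Since $P_s$ contracts the supremum norm, $1\le\Gamma(t)\le8N^3$. The semigroup property gives $\Gamma(2t)\le\Gamma(t)^2$.

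**Proposition 8.** *For each $\epsilon>0$ there is $t_\epsilon\in(0,1]$, independent of $N$, such that*
$$[P_tF]\le1+\epsilon\,\Gamma(t)^2\qquad\text{whenever }t\le t_\epsilon\text{ and }\|F\|\le1 .$$

This implies Theorem 3, as follows. By Lemma 5,
$$\Gamma(t)\le C_*\big(2+\epsilon\Gamma(t)^2\big)\qquad(t\le t_\epsilon).\tag{11}$$
Taking $\epsilon=(8N^3)^{-2}$ shows that $\Gamma\le3C_*$ on an initial interval, which may depend on $N$.

Now take $\epsilon=(3C_*)^{-4}$. If $t\le t_\epsilon$ and $\Gamma(t/2)\le3C_*$, then $\Gamma(t)\le(3C_*)^2$, and (11) improves this to $\Gamma(t)\le3C_*$. Repeated doubling gives $\Gamma(t_\epsilon)\le3C_*$ for every $N$. The semigroup property then gives Theorem 3.

*Proof of Proposition 8.* Let $t\le1$, $\Gamma=\Gamma(t)$ and $u_s=P_{t-s}F$. Fix $\mu\in\mathcal M_N$ and nonzero $\nu^1_0,\nu^2_0,\nu^3_0\in\mathcal M_N$. Put $\ell=\max_i|\nu_0^i|\ge1/N$. Let $L\ge1$ and $\theta\in(0,1)$ be parameters, and put $\tau=\min(t,L\ell)$. Constants $C_L$ may also depend on $L$.

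Start $Z$ from $\mu$. Let $\nu^1,\nu^2,\nu^3$ be auxiliary systems started from the $\nu_0^i$, independent of each other and of $Z$, with the deterministic rate
$$\bar\gamma_s(x)=\mathbb E\gamma(Z_s,x).$$
Write $\Delta_i=\Delta_{\nu^i_s}$ and $m=m_s=\sum_i|\nu^i_s|$. Lemma 4(a) gives
$$\mathbb Em_s^p\le C_L\ell^p\qquad(s\le\tau,\ 0\le p\le3).\tag{12}$$
For $\{i,j,k\}=\{1,2,3\}$, define
$$G_s=\Delta_1\Delta_2\Delta_3u_s(Z_s),\qquad\Phi^i_s(\eta)=\Delta_j\Delta_ku_s(\eta+\nu^i_s).$$
We must bound $|G_0|/\ell^{2+\alpha}$. The random functions $\Phi^i_s$ are independent of $Z$, and satisfy
$$\|\Phi^i_s\|\le4\Gamma,\qquad\|\Phi^i_s\|_\infty\le\Gamma m^2,\qquad|H\Phi^i_s|\le2\Gamma m^\alpha.\tag{13}$$

**Step 1: the terminal value.** If $\tau=t$, then (5), independence and Jensen's inequality give $\mathbb E|G_\tau|\le\ell^{2+\alpha}$. If $\tau=L\ell$, then (5) and Lemma 4(b) give $\mathbb E|G_\tau|\le C\Gamma\ell^3(L\ell)^{\alpha-1}$. In both cases,
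$$\ell^{-2-\alpha}\,\mathbb E|G_\tau|\le1+C\Gamma L^{\alpha-1}.\tag{14}$$

**Step 2: the drifts.** For $I\subset\{1,2,3\}$ put $\nu^I=\sum_{i\in I}\nu^i$. Apply (4) to $u_s(Z_s+\nu_s^I)$. In the integral against $Z_s$, replace $\gamma(Z_s+\nu^I_s,x)-\gamma(Z_s,x)$ by $\sum_{i\in I}\Delta_i\gamma(Z_s,x)$. In the integral against $\nu^I_s$, replace $\gamma(Z_s+\nu_s^I,x)$ by $\gamma(Z_s,x)$. By (1) and (2), the drift equals
$$\tfrac12\sum_{i\in I}\int Hu_s(Z_s+\nu^I_s,x)\,\kappa_i(dx)+e_I,\qquad|e_I|\le C\Gamma\min(m^{1+\alpha},m^{1+\beta}),\tag{15}$$
where
$$\kappa_i(dx)=\big(\bar\gamma_s(x)-\gamma(Z_s,x)\big)\nu^i_s(dx)-\Delta_i\gamma(Z_s,x)Z_s(dx).$$
Each $\kappa_i$ has total variation at most $Cm$.

Both $G_s$ and $\Phi^i_s(Z_s)$ are alternating sums of the terms $u_s(Z_s+\nu^I_s)$. In either sum, each of $\kappa_1,\kappa_2,\kappa_3$ is integrated against a difference of $Hu_s$ of order at least one. Such a difference is bounded by $2\Gamma m^\alpha$. Therefore
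$$\text{the drifts of }G_s\text{ and }\Phi^i_s(Z_s)\text{ are at most }C\Gamma m^{1+\alpha}\text{ in absolute value.}\tag{16}$$
This uses only the boundedness of $\bar\gamma$. It remains true if $Z$ is restarted from any configuration at any time, with the auxiliary systems unchanged.

More precisely, (15) shows that the drift $d_s$ of $G_s$ satisfies
$$|d_s|\le Cm\mathbf 1_{|Z_s|<R}\sum_i\int|H\Phi^i_s(Z_s,\cdot)|\,dZ_s+C\Gamma m^\alpha\sum_i\int|\bar\gamma_s-\gamma(Z_s,\cdot)|\,d\nu^i_s+C\Gamma m^{1+\beta}.\tag{17}$$

If $\ell\ge\sqrt t$, then (12) and (16) already give
$$\ell^{-2-\alpha}\int_0^\tau\mathbb E|d_s|\,ds\le C_L\Gamma\sqrt t.\tag{18}$$
Assume from now on that $\ell<\sqrt t$. By independence, Lemma 6 and (12), the last two terms of (17) have expectation at most
$$C_L\Gamma\big(\ell^{1+\alpha+\beta/2}+\ell^{1+\beta}\big).$$
If $|\mu|>2R$, the first term has expectation at most $C_L\Gamma\ell^{2+\alpha}$, by Lemma 6 and (13). It remains to treat the first term when $|\mu|\le2R$.

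**Step 3: the main term.** Fix $i$ and write $\Phi=\Phi^i$. Put $h=\theta^3\ell$ and
$$J_s=\mathbb E\int|H\Phi_s(Z_s,x)|^2Z_s(dx).$$
Consider a block $[nh,(n+1)h]$, with $n\geq 0$ an integer, such that $r=(n+3)h\le\tau$. Let $(\mathcal G_s)$ be the filtration of the auxiliary systems. For $nh\le s\le r$, define the random functions
$$w_s=P_{r-s}\Phi_r,\qquad\Psi_s=\mathbb E[w_s\mid\mathcal G_s].$$
The conditional expectation is taken pointwise, by integrating over the future of the auxiliary systems. Both functions have norm at most $4\Gamma^2$.

Apply (16) with $Z$ restarted at time $s$ from an arbitrary configuration. This gives
$$\|\Phi_s-\Psi_s\|_\infty\le C\Gamma\int_s^r\mathbb E[m_q^{1+\alpha}\mid\mathcal G_s]\,dq .$$
By (12), the right side has $L^2$ norm at most $C_L\Gamma h\ell^{1+\alpha}$. Now apply (6) with $\rho=\theta\ell$. It bounds $|H(\Phi_s-\Psi_s)|$ everywhere by a $\mathcal G_s$-measurable variable of $L^2$ norm at most $C_L\Gamma^2\theta^\alpha\ell^\alpha$. Independence and Jensen's inequality give
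$$J_s\le C_L\Gamma^4\theta^{2\alpha}\ell^{2\alpha}+2\,\mathbb E\int|Hw_s(Z_s,x)|^2Z_s(dx).$$

Condition on the auxiliary systems and on $Z_{nh}$. By (13), Proposition 7 applies to $w$ with $a=\Gamma m_r^2$ and $\lambda=4\Gamma^2$. Hence
$$\frac1h\int_{nh}^{(n+1)h}J_s\,ds\le C_L\Gamma^4\big(\theta^{2\alpha}\ell^{2\alpha}+\ell^2h^{-3/2}+h^{2\alpha}\big).$$
These blocks cover $[0,\tau]$ except for an interval of length at most $3h$. On that interval, $J_s\le C_L\Gamma^2\ell^{2\alpha}$ by (13). Thus
$$\int_0^\tau J_s\,ds\le C_L\Gamma^4\ell^{1+2\alpha}\big(\theta^{2\alpha}+\theta^{-9/2}\ell^{1/2-2\alpha}\big).$$
Also $\int_0^\tau\mathbb E[m_s^2|Z_s|]\,ds\le C_L\ell^3$. Cauchy–Schwarz now bounds the first term of (17). Altogether, for $\ell<\sqrt t$ and every $\mu$,
$$\ell^{-2-\alpha}\int_0^\tau\mathbb E|d_s|\,ds\le C_L\Gamma^2\big(\theta^\alpha+\theta^{-9/4}\ell^{1/4-\alpha}+\ell^{\beta/2}+\ell^{\beta-\alpha}\big).\tag{19}$$

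**Step 4: choice of parameters.** We have $|G_0|\le\mathbb E|G_\tau|+\int_0^\tau\mathbb E|d_s|\,ds$, and all powers of $\ell$ on the right of (19) are positive. In (14), (18) and (19), first choose $L$ large, then $\theta$ small, and then $t_\epsilon$ small. This gives $|G_0|\le(1+\epsilon\Gamma^2)\ell^{2+\alpha}$ for $t\le t_\epsilon$. ∎

## 6. Proof of Theorem 1

Suppose first that $b=0$, and let $X$ be a solution on $[0,t]$.

**Localization.** Fix $R_0>0$. Choose a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,R_0]$ and to $0$ on $[R_0+1,\infty)$. Put
$$\tilde\gamma(\mu,x)=1+\chi(|\mu|)(\gamma(\mu,x)-1).$$
This rate satisfies the assumptions of Section 2 with $R=R_0+1$. For increments of mass at most one, (1) follows from the product rule. A larger $\nu$ can be split into small pieces. For $|\nu'|>1$, the first-difference bound implies the second-difference bound. In this section, $P$ and $B$ refer to $\tilde\gamma$.

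Let $\sigma=t\wedge\inf\{s:|X_s|\ge R_0\}$. Write $\mathbb E'$ for expectation restricted to $\{|X_0|<R_0\}$.

**Poissonization.** For $\mu\in\mathcal M$, let $N\Pi_\mu$ be a Poisson random measure with intensity $N\mu$. Put $\Lambda f(\mu)=\mathbf Ef(\Pi_\mu)$, where $\mathbf E$ averages over the Poisson measure only. Mecke's formula reads
$$\mathbf E\int k(\Pi_\mu-\varepsilon_x,x)\,\Pi_\mu(dx)=\int\mathbf Ek(\Pi_\mu,x)\,\mu(dx).\tag{20}$$
We claim that, for $r\le t$ and Borel $f$ on $\mathcal M_N$ growing at most linearly in the mass,
$$\mathbb E'\,\Lambda S_{r-r\wedge\sigma}f(X_{r\wedge\sigma})=\mathbb E'\,\Lambda S_rf(X_0)+\mathbb E'\int_0^{r\wedge\sigma}\Lambda\big[T_{\gamma(X_s,\cdot)}S_{r-s}f\big](X_s)\,ds.\tag{21}$$

First take $f(\sum_i\varepsilon_{x_i})=\prod_i(1-\phi(x_i))$, with $\phi\in D(A)$ and $0\le\phi\le1$. Put $\phi_s=S_{r-s}\phi$. Then
$$\Lambda S_{r-s}f(\mu)=e^{-N\mu(\phi_s)},\qquad\Lambda[T_gS_{r-s}f](\mu)=\tfrac12N^2\mu(g\phi_s^2)e^{-N\mu(\phi_s)} .$$
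By the standard extension of the martingale problem to time-dependent test functions, $X_s(\phi_s)$ is a continuous local martingale with bracket $\int X_s(\gamma(X_s,\cdot)\phi_s^2)\,ds$. Itô's formula and optional stopping give (21) for this $f$.

Approximation by resolvents extends (21) to all $\phi\in C_0(E)$ with $0\le\phi\le1$. The resulting functions $f$ form a multiplicative class that contains $1$ and generates the Borel sets of $\mathcal M_N$. Each term of (21) is the integral of $f$ against a finite signed measure whose total variation integrates the mass. The monotone class theorem proves the claim.

**Comparison with the particle system.** Let $F(\mu)=e^{-\mu(\phi)}$, with $\phi\ge0$ bounded and continuous. Then $\|F\|$ is bounded uniformly in $N$. Put $u_s=P_{t-s}F$.

Apply (21) with $(r,f)=(t,F)$. Add the integral over $r\in[0,t]$ of (21) with $f=Bu_r$. By (3), Fubini's theorem and (20),
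$$\begin{aligned}&\mathbb E'\Lambda u_\sigma(X_\sigma)-\mathbb E'\Lambda u_0(X_0)=\mathbb E'\int_0^\sigma\Lambda\big[T_{\gamma(X_s,\cdot)}u_s-Bu_s\big](X_s)\,ds\\&\qquad=\tfrac12\,\mathbb E'\int_0^\sigma\!\!\int\mathbf E\Big[\big(\gamma(X_s,x)-\tilde\gamma(\Pi_{X_s}+\varepsilon_x,x)\big)D_xD_xu_s(\Pi_{X_s})\Big]X_s(dx)\,ds .\end{aligned}$$
Theorem 3 bounds $D_xD_xu_s$ uniformly in $N$. For $s<\sigma$, we have $\gamma(X_s,x)=\tilde\gamma(X_s,x)$. For fixed $\mu$ and $x$, the measure $\Pi_\mu+\varepsilon_x$ converges weakly to $\mu$ in probability as $N\to\infty$. So the right side tends to zero, by continuity of $\tilde\gamma(\cdot,x)$ and dominated convergence.

Since $0\le u_s\le1$ and $\Lambda F\to F$ pointwise, it follows that
$$\limsup_{N\to\infty}\big|\mathbb EF(X_t)-\mathbb E'\Lambda u_0(X_0)\big|\le\mathbb P\Big(\sup_{s\le t}|X_s|\ge R_0\Big).$$
The term $\mathbb E'\Lambda u_0(X_0)$ depends on $X$ only through its initial law. Apply this bound to two solutions with the same initial law, and let $R_0\to\infty$. Their Laplace functionals at time $t$ agree.

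Thus one-dimensional distributions are unique for every initial law. If a solution is reweighted by a bounded density measurable at time $s$, its shift by $s$ is again a solution. Induction on the number of time points therefore gives uniqueness of all finite-dimensional distributions.

**The growth term.** For general $b$ we use Dawson's argument [D]. Extend $M$ to a local martingale measure, and let $\mathcal E$ be the stochastic exponential of $-\iint(b/\gamma)(X_s,x)\,M(ds,dx)$. This integral has bounded bracket up to $\sigma$, so $\mathcal E_\sigma\mathbb P$ is a probability measure. Under it, $|X_{\cdot\wedge\sigma}|$ is a nonnegative local martingale. Hence
$$\mathbb E[\mathcal E_\sigma;\ \sigma<t]\le\mathbb E[1\wedge(|X_0|/R_0)]\longrightarrow0\qquad(R_0\to\infty),$$
and so $\mathbb E\mathcal E_t=1$.

Under $\mathbb Q=\mathcal E_t\mathbb P$, the process $X$ solves $\mathrm{MP}(A,\gamma,0)$ on $[0,t]$, so its $\mathbb Q$-law is determined. The density $d\mathbb P/d\mathbb Q$ is the stochastic exponential of the integral of $b/\gamma$ against the martingale measure of that solution. It is therefore a functional of $X$ determined by this law. Hence the $\mathbb P$-law of $X$ is determined too. ∎

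## 7. Proof of Theorem 2

We construct a rate that reads the past branching rate from the sizes of the surviving families, and then perpetuates it.

Let $\mathcal C=\{0,1\}^{\mathbb N}$. Let $Y$ be the classical superprocess on $\mathcal C$ with no motion and rate $1$, started from the uniform probability measure. The masses of disjoint cylinders $O$ are independent Feller diffusions, with
$$\mathbb Ee^{-vY_s(O)}=\exp\Big(-\frac{Y_0(O)v}{1+vs/2}\Big).$$

For $k\ge1$ put $t_k=2^{-k}$. For $t\in I_k=[t_k,2t_k]$, define
$$a(t)=t_k^{1/4}\sin^2(\pi t/t_k),\qquad v_k(t)=\frac2{3t_k-t},\qquad\Theta_k(t,\mu)=t_k\sum_Oe^{-v_k(t)\mu(O)}-e^{-2/3}.$$
The sum runs over the $2^k$ cylinders of length $k$. Let $\tau_\pm(t)=t\pm\int_0^ta$. Then $\tau_\pm(t_k)=t_k(1\pm ct_k^{1/4})$ for a constant $c\in(0,1)$.

Consider the processes $\xi^\pm_k(t)=\pm\Theta_k(t,Y_{\tau_\pm(t)})$ on $I_k$. At time $t_k$, each has variance at most $t_k$ and mean
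$$\pm\Big(e^{-2/(3\pm ct_k^{1/4})}-e^{-2/3}\Big)\ge3c't_k^{1/4},$$
where $c'>0$ does not depend on $k$.

Since $\dot v_k=v_k^2/2$, Itô's formula shows that both processes have nonnegative drift. Since $t_kv_k\le2$, their martingale parts have variance at most $8t_k$ on $I_k$. Chebyshev's and Doob's inequalities give
$$\mathbb P\Big(\inf_{I_k}\xi^\pm_k<c't_k^{1/4}\Big)\le9t_k^{1/2}/c'^2 .\tag{22}$$

Let $\psi(y)=\max(-1,\min(y,1))$, and define
$$g(t,\mu)=1+a(t)\,\psi\Big(\frac{\Theta_k(t,\mu)}{c't_k^{1/4}}\Big)\qquad(t\in I_k).$$
Put $g=1$ for $t=0$ and for $t\ge1$. The function $g$ is jointly continuous, because $a$ vanishes at the endpoints of each $I_k$ and tends to $0$ at $0$. It takes values in $[1-2^{-1/4},2]$, and it is $(2/c')$-Lipschitz in $\mu$ for total variation.

By (22) and the Borel–Cantelli lemma, almost surely both $\tau_+$ and $\tau_-$ solve
$$\dot\tau(t)=g(t,Y_{\tau(t)}),\qquad\tau(0)=0,\tag{23}$$
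on some initial interval. Hence the maximal and minimal solutions of (23) satisfy $\tau^{\max}\ge\tau^{\min}$ everywhere, with strict inequality for all sufficiently small $t>0$.

Their inverses are the extremal solutions of $dt/ds=1/g(t,Y_s)$. These are adapted to the filtration of $Y$: they are monotone limits of the unique solutions obtained by replacing $1/g$ with its Lipschitz sup- and inf-convolutions in $t$. Thus $\tau^{\max}(t)$ and $\tau^{\min}(t)$ are bounded stopping times.

Take $E=\mathcal C\times[0,\infty)$, with the Feller motion that increases the second coordinate at unit speed. Put
$$\gamma(\mu,(z,t))=g(t,\bar\mu),$$
where $\bar\mu$ is the projection of $\mu$ to $\mathcal C$. For either extremal solution $\tau$, the time-changed process $X_t=Y_{\tau(t)}\otimes\delta_t$ solves $\mathrm{MP}(A,\gamma,0)$ from $Y_0\otimes\delta_0$.

The path functional $\int_0^tg(s,\bar X_s)\,ds$ equals $\tau(t)$. For some fixed $t>0$, its expectation is strictly larger for $\tau^{\max}$ than for $\tau^{\min}$. The two solutions therefore have different laws. ∎
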